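\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\IP}{\mathbb P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\varepsilon}

\title{Localization and a flat/rough dichotomy for the KPZ equation\\ with a general convex nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The weak and strong disorder phases of the KPZ equation have been studied in detail through the Hopf--Cole transform, which is lost when $|\nabla h|^2$ is replaced by another function of the gradient. We consider the randomly kicked equation with any uniformly convex nonlinearity of bounded Hessian. We prove that in every dimension, at every noise strength and every slope, it is in exactly one of two phases. In the flat phase the height at time $n$ has variance $O(\log n)$ and the associated polymer is delocalized. In the rough phase the surface is rougher than logarithmic and the polymer is localized, with an asymptotically purely atomic endpoint. The rough phase occurs at every noise strength when $d=1$, at every noise strength and almost every slope when $d=2$, and at large noise when $d\ge3$. For this class of equations, and up to a closed null set of slopes when $d=2$, this proves the localization part of a conjecture of Bakhtin and Khanin. The proofs combine a one-sided substitute for the Hopf--Cole formula with the insertion of time slabs into the environment.
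\end{abstract}

\section{Introduction}
The theorems are stated in full in Section \ref{sec:results}.

\subsection{The KPZ equation with a general nonlinearity}
The KPZ equation is meant to describe an interface whose growth speed is some function $H$ of the local slope. The usual term $|\nabla h|^2$ stands for the second order expansion of $H$. We keep $H$ and study
\begin{equation}\label{eq:KPZ}
\partial_t h=\frac12\Delta h+H(\nabla h)+\beta\sum_{k\ge0}\delta(t-k)\,\xi_k(x),\qquad h(0^-,x)=p\cdot x,\quad x\in\R^d.
\end{equation}
Here $\beta>0$ is the noise strength and $p\in\R^d$ is the slope. The kicks are $\xi_k=\phi\star\eta_k$, where the $\eta_k$ are independent white noises on $\R^d$ and $\phi\ge0$ is smooth, symmetric, compactly supported and not identically zero. Their covariance is $V=\phi\star\phi$. We assume throughout that $H\in C^2(\R^d)$ and
\begin{equation}\label{eq:H}
\lambda\,\mathrm{Id}\le\nabla^2H\le\lambda'\,\mathrm{Id}\qquad\text{for some }0<\lambda\le\lambda'<\infty.
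\end{equation}
No symmetry of $H$ is required, and $\lambda'/\lambda$ is arbitrary.

The solution is given by a stochastic control formula \cite{FS,BK}. Call a law $\nu$ on $C([0,n];\R^d)$ \emph{admissible from $x$} if it has finite relative entropy with respect to the Wiener measure started at $x$. Under such a law the canonical process $X$ is a Brownian motion with an adapted drift $\alpha$, and the relative entropy equals $\frac12\nu\big(\int_0^n|\alpha_t|^2\dd t\big)$ \cite{Fo}. With $L(\alpha)=\sup_q\{q\cdot\alpha-H(p+q)\}$, set
\begin{equation}\label{eq:control}
J_n(\nu)=\nu\Big(\beta\sum_{k=1}^n\xi_k(X_k)-\int_0^nL(\alpha_t)\dd t\Big),\qquad h_n(x)=\sup_{\nu\text{ admissible from }x}J_n(\nu).
\end{equation}
Once the kicks are relabelled backwards in time, $h_n(x)=h(n^-,x)-p\cdot x$. We write $h_n$ for $h_n(0)$.

For $x=0$ the supremum is attained at a unique law $\mu_n$. It is the diffusion with drift $\nabla H(\nabla h)$ run backwards in time, which Bakhtin and Khanin \cite{BK} call the \emph{generalized directed polymer}. If $H(q)=\lambda|q|^2/2$, then $\mu_n$ is the usual Gibbs measure and $e^{\lambda h_n}$ is its partition function. For other $H$, neither has an explicit formula.

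\subsection{Weak and strong disorder}
For $H(q)=\lambda|q|^2/2$ and its lattice and white-in-time versions, the phase diagram is well understood. When $d\ge3$ there is a weak disorder region. Edwards--Wilkinson fluctuations were obtained there for small $\beta$ in \cite{MU,DGRZ}, and in the whole $L^2$-region by Cosco, Nakajima and Nakashima \cite{CNN} and by Lygkonis and Zygouras \cite{LZ}. When the quenched and annealed free energies differ, the endpoint of the polymer is localized \cite{CH,CSY}, and in fact asymptotically purely atomic \cite{Va,BC}. They differ for all $\beta>0$ when $d=1$ \cite{CV} and $d=2$ \cite{La}. On the lattice, Junk and Lacoin \cite{JL} proved that no phase lies between these two.

All of this theory starts from the martingale $e^{\lambda h_n}/\E e^{\lambda h_n}$. For general $H$ there is no such martingale, and no computable annealed free energy to compare with. The available results are of a different kind, such as regularity of the effective Lagrangian \cite{BD} and sublinear variance bounds for related models \cite{MN,Ch}. Gaussian limits without the Hopf--Cole transform were obtained in \cite{CGT} for a Burgers equation with an explicit invariant measure.

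Bakhtin and Khanin \cite[Section 3]{BK} conjectured that the picture survives for general convex $H$. The generalized polymer should be localized when $d=1,2$, and should pass from diffusive to localized as $\beta$ grows when $d\ge3$. For anisotropic quadratic $H$ in $d=2$, this agrees with Wolf's prediction \cite{Wo} that the nonlinearity is relevant when its Hessian is definite. We know of no published proof of localization for a non-quadratic $H$.

\subsection{Presentation of the results}
We describe the phases through the growth speed and the moment Lyapunov exponents,
\begin{equation}\label{eq:Lambda}
v=\lim_{n\to\infty}\frac1n\E h_n,\qquad\Lambda(\theta)=\lim_{n\to\infty}\frac1n\log\E e^{\theta h_n}\ge\theta v\quad(\theta>0).
\end{equation}

Our first main result is a zero-one law (Theorem \ref{th:dich}). Either $\Lambda(\theta)=\theta v$ on the whole interval $(0,\lambda]$, or $\Lambda(\theta)>\theta v$ for every $\theta>0$. In the first case the surface is flat up to logarithms and the polymer is delocalized (Theorem \ref{th:flat}). In the second the surface is rougher than logarithmic and the polymer is localized, both at its endpoint and along its length (Theorem \ref{th:rough}). So localization and super-logarithmic roughness are equivalent, with no assumption on $d$, $\beta$ or $p$. The zero-one law fails for the polymer on a tree, where $\Lambda$ is linear up to a freezing point that can lie anywhere in $(0,\lambda)$ \cite{DS}.

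Our second main result locates the rough phase (Theorem \ref{th:where}). The delicate case is $d=2$, where the nonlinearity is only marginally relevant. We show that it is relevant at arbitrarily weak noise, for almost every slope. At such slopes the height does not have the logarithmic roughness of the Edwards--Wilkinson equation.

Two tools replace the Hopf--Cole transform. The lower bound in \eqref{eq:H} shows that $h_n$ responds to any perturbation at least as strongly as a Gibbs measure at inverse temperature $\lambda$ would (Lemma \ref{lem:gibbs}). We also insert fresh time slabs into the environment and translate everything that comes after them (Lemma \ref{lem:insert}). This lets us compare different horizons without any information on $\mu_n$.

\subsection{Additional comments}
Several questions are not settled here. When $d=2$ we cannot rule out a closed null set of exceptional slopes, unless $H$ is a quadratic form. We do not treat the diffusive half of the conjecture: we do not prove that the flat phase is nonempty for non-quadratic $H$, nor that there is a single critical $\beta$. In the rough phase one expects power-law fluctuations, and we only prove that the roughness exceeds every multiple of $\log n$. Finally, we use kicks, as white-in-time forcing would need further regularity estimates.

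Some ideas come from elsewhere. That a spread-out polymer averages fresh disorder is the mechanism of \cite{Va,BC}. The counting in Section \ref{sec:flat} is in the spirit of Kesten's pattern theorem \cite{Ke}, and rare high peaks are also central in \cite{JL}. Our use of Ehrhard's inequality follows \cite{PV}. Proposition \ref{prop:second} is an exponential version of the variance bound of Newman and Piza \cite{NP}, who also worked in directions of finite curvature.

\section{Statement of the results}\label{sec:results}
For $z\in\Z^d$ let $\square_z=z+[0,1)^d$. Define the overlap at time $t$ and the roughness by
\[
I_{n,t}=\sum_{z\in\Z^d}\mu_n(X_t\in\square_z)^2,\qquad M_n=\E\sup_{|x|\le n}\big(h_n(x)-h_n(0)\big).
\]

\subsection{On the dichotomy}
\begin{theorem}\label{th:dich}
Let $d\ge1$, $\beta>0$ and $p\in\R^d$. The limits in \eqref{eq:Lambda} exist and are finite, and exactly one of the following holds:
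\begin{itemize}
\item[\rm(F)] $\Lambda(\theta)=\theta v$ for all $\theta\in(0,\lambda]$;
\item[\rm(R)] $\Lambda(\theta)>\theta v$ for all $\theta>0$.
\end{itemize}
The set of $(\beta,p)$ for which {\rm(R)} holds is open.
\end{theorem}
In particular, every transition point belongs to (F).

\subsection{On the two phases}
\begin{theorem}[The flat phase]\label{th:flat}
Under {\rm(F)} there are $c,C>0$ such that for all $n\ge2$:
\begin{itemize}
\item[\rm(i)] $\Var(h_n)\le C\log n$, \ $0\le nv-\E h_n\le C\log n$, \ and \ $M_n\le C\log n$;
\item[\rm(ii)] $\frac1n\sum_{t=1}^n\E I_{n,t}\le Cn^{-c}$.
\end{itemize}
\end{theorem}

\begin{theorem}[The rough phase]\label{th:rough}
Under {\rm(R)} the following hold.
\begin{itemize}
\item[\rm(i)] The endpoint is asymptotically purely atomic: almost surely,
\[
\lim_{\delta\to0}\ \limsup_{N\to\infty}\ \frac1N\sum_{n=1}^N\ \sum_{z:\ \mu_n(X_n\in\square_z)\le\delta}\mu_n(X_n\in\square_z)=0.
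\]
\item[\rm(ii)] For every $\e>0$ there is $\delta>0$ such that $\min_{1\le t\le n}\E I_{n,t}\ge\delta$ for all $n$ outside a set of upper density at most $\e$.
\item[\rm(iii)] For every $K$, the set of $n$ with $M_n\le K\log n$ has density zero.
\end{itemize}
\end{theorem}
By (i), almost surely some unit cube carries a fixed amount of the endpoint mass for infinitely many $n$. This is the form of localization described in \cite{BK}.

\subsection{On the location of the rough phase}
\begin{theorem}\label{th:where}
Alternative {\rm(R)} holds in each of the following cases.
\begin{itemize}
\item[\rm(i)] $d=1$, for all $\beta>0$ and all $p$.
\item[\rm(ii)] $d=2$, for all $\beta>0$ and all $p$ outside a closed Lebesgue-null set, which may depend on $\beta$. This set is empty if $H$ is a positive definite quadratic form.
\item[\rm(iii)] $d\ge3$, for all $p$ and all $\beta\ge\beta_0(p)$.
\end{itemize}
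\end{theorem}

\paragraph{Structure of the article}
Section \ref{sec:tools} sets up the two tools. Section \ref{sec:loc} proves localization, Section \ref{sec:flat} completes the proofs of Theorems \ref{th:dich}--\ref{th:rough}, and Section \ref{sec:low} proves Theorem \ref{th:where}. The finite-size estimates used throughout are proved in Appendix \ref{app}.

\paragraph{Some notations}
\begin{itemize}
\item $\IP$ and $\E$ refer to the kicks, and $\mathcal F_n=\sigma(\xi_1,\dots,\xi_n)$.
\item $m_n=\E h_n$ and $\Delta_n=nv-m_n$.
\item $[x]$ is the point $z\in\Z^d$ with $x\in\square_z$, and $D_n=\sum_{k=1}^n|X_k-X_{k-1}|$.
\item $\KL$ is relative entropy and $\Ent$ is Shannon entropy.
\item For a function $\Psi$ of $(X_1,\dots,X_n)$ with values in $[-\infty,\infty)$, bounded above by a function of linear growth, $h_n[\Psi]=\sup_\nu\{J_n(\nu)+\nu(\Psi)\}$. The supremum is over laws admissible from $0$.
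\item Constants $c,C$ may change from line to line. They may depend on $d,H,\phi,\beta,p$ and on the exponents $\theta$ in use, locally uniformly in $p$.
\end{itemize}

\section{Substitutes for the Hopf--Cole transform}\label{sec:tools}
\subsection{The control problem}
We use the following standard facts \cite{FS,Fo}. By \eqref{eq:H}, $(\lambda')^{-1}\mathrm{Id}\le\nabla^2L\le\lambda^{-1}\mathrm{Id}$. If $G$ is convex with at most quadratic growth, then $\nu\mapsto\nu(\int G(\alpha_t)\dd t)$ is convex. Indeed the drift of a mixture is the average of the drifts, weighted by the conditional probabilities of the components. In particular $J_n$ is strictly concave, and the direct method gives the unique maximizer $\mu_n$. By dynamic programming,
\[
h_n(\cdot)=T_1\cdots T_n0,\qquad T_kf(x)=\sup_{\nu\text{ admissible from }x}\nu\Big(\beta\xi_k(X_1)+f(X_1)-\int_0^1L(\alpha_t)\dd t\Big).
\]

Let $\mathcal S$ be the class of continuous functions of at most linear growth such that
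\[
f(x+z)+f(x-z)\ge2f(x)-|z|^2/\lambda\qquad\text{for all }x,z.
\]
The operator $T_k$ takes values in $\mathcal S$. To see this, compare a path $X$ from $x$ with the paths $X_t\pm(1-t)z$. They have the same endpoint, and $L(\alpha+z)+L(\alpha-z)\le2L(\alpha)+|z|^2/\lambda$. For $f\in\mathcal S$ and any symmetric probability $\varrho$ on the unit ball, averaging over $z$ gives
\begin{equation}\label{eq:mean}
f(x)\le\int f(x+z)\varrho(\mathrm dz)+\frac1{2\lambda},\qquad\text{and hence}\qquad e^{\theta f(x)}\le C\int_{|z|\le1}e^{\theta f(x+z)}\dd z.
\end{equation}

Let $h'_\ell=T_{n+1}\cdots T_{n+\ell}0$. It is stationary in space and independent of $\mathcal F_n$, and
\begin{equation}\label{eq:super}
h_{n+\ell}=h_n[h'_\ell(X_n)]\ge h_n+\mu_n\big(h'_\ell(X_n)\big).
\end{equation}
So $m_{n+\ell}\ge m_n+m_\ell$. With the bound $m_n\le Cn$ from Proposition \ref{prop:fs} below, $v$ exists and $0\le\Delta_n=o(n)$. Since $h_n$ is a $\beta\sqrt{nV(0)}$-Lipschitz function of the white noises, Gaussian concentration gives $h_n/n\to v$ almost surely.

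\begin{lemma}\label{lem:gibbs}
We have $h_n[\Psi]\ge h_n+\lambda^{-1}\log\mu_n(e^{\lambda\Psi})$. Consequently, for $0<\theta\le\lambda$,
\begin{equation}\label{eq:gibbs}
e^{\theta h_n[\Psi]}\ge e^{\theta h_n}\mu_n(e^{\theta\Psi}).
\end{equation}
\end{lemma}
\begin{proof}
Write $\mu=\mu_n$ and let $\mathsf W$ be the Wiener measure. The function $|\alpha|^2/(2\lambda)-L(\alpha)$ is convex, so $J_n+\lambda^{-1}\KL(\cdot|\mathsf W)$ is convex. On laws with a bounded density with respect to $\mu$, the difference $\KL(\cdot|\mathsf W)-\KL(\cdot|\mu)$ is finite and linear. So $\Theta=J_n+\lambda^{-1}\KL(\cdot|\mu)$ is convex on these laws.

Let $\nu$ be one of them. For small $\e>0$, so is $\nu_\e=\mu-\e(\nu-\mu)$, and $\KL(\nu_\e|\mu)=O(\e^2)$. Since $(1+\e)\mu=\e\nu+\nu_\e$ and $\mu$ maximizes $J_n$,
\[
(1+\e)h_n\le\e\,\Theta(\nu)+\Theta(\nu_\e)\le\e\,\Theta(\nu)+h_n+O(\e^2).
\]
Hence $J_n(\nu)\ge h_n-\lambda^{-1}\KL(\nu|\mu)$. Take $\nu$ proportional to $e^{\lambda(\Psi\wedge R)}\mu$ and let $R\to\infty$ to get the first claim. The second follows by Jensen's inequality.
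\end{proof}

\subsection{Connectors and insertion}
A connector plays the role of a point-to-point free energy.
\begin{definition}
A \emph{connector} of length $\ell$ and displacement $y\in\Z^d$ is a random variable $B$ with the following properties. It has finite moments of all orders and depends only on the restrictions of $\xi_1,\dots,\xi_\ell$ to a ball around $0$, whose radius we call its range. Moreover, if $B(z)$ denotes $B$ computed from the kicks $\xi_k(z+\cdot)$, $z\in\Z^d$, then
\begin{equation}\label{eq:conn}
T_1\cdots T_\ell f(x)\ge f(x+y)+B([x])\qquad\text{for all }f\in\mathcal S,\ x\in\R^d.
\end{equation}
\end{definition}
Connectors can be concatenated. If $B^{(i)}$ is computed from $\xi_{i\ell+1},\dots,\xi_{(i+1)\ell}$, then iterating \eqref{eq:conn} shows that $\sum_{i<j}B^{(i)}(iy)$ is a connector of length $j\ell$ and displacement $jy$. It is a sum of $j$ independent copies of $B$.

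\begin{proposition}[Finite-size estimates]\label{prop:fs}
For every $\theta>0$ the limit $\Lambda(\theta)$ exists and is finite, and the following hold.
\begin{itemize}
\item[\rm(a)] $\E e^{\theta h_n[D_n]}\le e^{Cn}$ and $|m_n|\le Cn$.
\item[\rm(b)] If $f$ is a stationary random element of $\mathcal S$ independent of $\mathcal F_r$, then
\[
\E e^{\theta T_1\cdots T_rf(0)}\le Cr^d\,\E e^{\theta h_r}\,\E e^{\theta f(0)}.
\]
\item[\rm(c)] $|\log\E e^{\theta h_n}-n\Lambda(\theta)|\le C\log n$ for $n\ge2$.
\item[\rm(d)] Every connector of length $\ell$ satisfies $\E e^{\theta B}\le e^{\ell\Lambda(\theta)}$. For each $\ell\ge3$ there is one with $\E e^{\theta B}\ge\ell^{-C}e^{\ell\Lambda(\theta)}$.
\item[\rm(e)] $\Lambda(\theta)\ge c_0\theta^2\beta^2-C_0\theta$, and $v\le C_0\beta\log\beta$ if $\beta\ge2$, where $c_0,C_0>0$ depend on neither $\theta$ nor $\beta$.
\end{itemize}
\end{proposition}

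Define
\[
\theta_*=\sup\big(\{0\}\cup\{\theta>0:\Lambda(\theta)=\theta v\}\big).
\]
It is finite by (e). The function $\Lambda(\theta)/\theta$ is continuous, nondecreasing and at least $v$. So it equals $v$ exactly on $(0,\theta_*]$.

\begin{lemma}[Rare high connectors]\label{lem:rare}
For each $\theta_1>\theta_*$ there is $C$ with the following property. For every $x\ge C$ there is a connector $B$ whose length $\ell$, displacement, range and $L^2$ norm are at most $Cx$, and which satisfies
\[
\IP(B\ge\ell v+x)\ge C^{-1}e^{-\theta_1x}.
\]
\end{lemma}
\begin{proof}
By (d) there is a connector $B_0$, of length $\ell_0$, such that $Y=B_0-\ell_0v$ has $\E e^{\theta_1Y}>1$. If $\mathcal I$ is the Cram\'er rate function of $Y$, this says that $\sup_a\{\theta_1a-\mathcal I(a)\}>0$. So there are $0<a'<a$ with $\mathcal I(a)<\theta_1a'$. By Cram\'er's lower bound, for large $j$ a sum of $j$ independent copies of $Y$ exceeds $a'j$ with probability at least $e^{-\theta_1a'j}$. Concatenate $j=\lceil x/a'\rceil$ copies of $B_0$.
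\end{proof}

Fix a connector $B$ of length $\ell$ and displacement $y$, and times $1\le t_1<\dots<t_k\le n$. We build a new environment from $\xi_1,\dots,\xi_n$. After each $\xi_{t_i}$ we insert a slab of $\ell$ fresh kicks. We then replace each original kick $\xi_t$ by $\xi_t(\cdot-i(t)y)$, where $i(t)$ is the number of slabs that precede it. The resulting $n+k\ell$ kicks are again i.i.d. Let $\tilde h$ be their height at the origin, and let $B_i(\cdot)$ be the connector field computed from the $i$th slab.

\begin{lemma}[Insertion]\label{lem:insert}
With $h_n$ and $\mu_n$ computed from the original kicks,
\[
\tilde h\ge h_n+\frac1\lambda\log\mu_n\Big(\exp\Big\{\lambda\sum_{i=1}^kB_i\big([X_{t_i}]+(i-1)y\big)\Big\}\Big).
\]
\end{lemma}
\begin{proof}
Apply to $0$ the operators of all kicks in the new sequence that come after the original kick number $t$. Let $u_t(x)$ be the value of the resulting function at $x+i(t)y$. Thus $\tilde h=u_0(0)$. Let $g_t=T_{t+1}u_{t+1}$ with the original operator $T_{t+1}$, and let $g_n=0$. By translation invariance, $u_t=g_t$ if $t$ is not an insertion time. Since $g_{t_i}\in\mathcal S$, \eqref{eq:conn} gives
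\[
u_{t_i}(x)\ge g_{t_i}(x)+B_i([x]+(i-1)y).
\]
Conditioning an admissible law at the successive integer times, we get $\tilde h\ge h_n[\Psi]$ with $\Psi=\sum_iB_i([X_{t_i}]+(i-1)y)$. Now apply Lemma \ref{lem:gibbs}.
\end{proof}

\section{Proofs of the localization results}\label{sec:loc}
In this section we assume only that $\Lambda(\lambda)>\lambda v$, and we prove (i) and (ii) of Theorem \ref{th:rough}.

\subsection{Heuristics}
A spread-out polymer averages over a fresh slab of length $\ell$. By Lemma \ref{lem:gibbs} the height then gains about $\ell\Lambda(\lambda)/\lambda$, which is more than $\ell v$. On the other hand, the expected gain from lengthening the horizon by $\ell$ is never less than $m_\ell=\ell v-o(\ell)$. The average gain is $\ell v$, so the polymer is rarely spread out.

\subsection{Averaging over a slab}
Let $\kappa=\frac14(\Lambda(\lambda)/\lambda-v)>0$. By Proposition \ref{prop:fs}(d), for every large $\ell$ there is a connector $B$ of length $\ell$ with $\lambda^{-1}\log\E e^{\lambda B}\ge\ell(v+3\kappa)$. For a deterministic measure $w$ on $\Z^d$ of total mass $|w|\in(0,1]$, put
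\[
Y(w)=\lambda^{-1}\log\sum_zw_ze^{\lambda B(z)}.
\]
\begin{lemma}\label{lem:avg}
Fix such an $\ell$ and $\e\in(0,1]$. Then $Y(w)$ is bounded in $L^2$ uniformly over $|w|\ge\e$. Moreover there is $\delta>0$ such that
\[
|w|\ge\e\ \text{ and }\ \sum_zw_z^2\le\delta\qquad\Longrightarrow\qquad\E Y(w)\ge\ell(v+2\kappa)+\lambda^{-1}\log\e.
\]
\end{lemma}
\begin{proof}
Let $\bar w=w/|w|$, so that $Y(w)=Y(\bar w)+\lambda^{-1}\log|w|$. The variable $Y(\bar w)$ lies between $\sum\bar w_zB(z)$ and $\lambda^{-1}\sum\bar w_ze^{\lambda B(z)}$, and both are bounded in $L^2$. Since $B$ has finite range, $\sum\bar w_ze^{\lambda B(z)}$ has variance at most $C_\ell\delta/\e^2$. So as $\delta\to0$, $Y(\bar w)$ tends to $\lambda^{-1}\log\E e^{\lambda B}$ in probability, and therefore in $L^1$, uniformly in $w$.
\end{proof}

\subsection{Proof of Theorem \ref{th:rough}(i)}
Fix $\e\in(0,1)$, take $\ell$ so large that $\lambda^{-1}\log\e\ge-\kappa\ell$, and take $\delta$ from Lemma \ref{lem:avg}. Let $w^n_z=\mu_n(X_n\in\square_z)$ if this number is at most $\delta$, and $w^n_z=0$ otherwise. Then $\sum_z(w^n_z)^2\le\delta$. Using the kicks $\xi_{n+1},\dots,\xi_{n+\ell}$, define
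\[
Y_n=Y(w^n)\ \text{ if }|w^n|\ge\e,\qquad Y_n=\mu_n\big(h'_\ell(X_n)\big)\ \text{ otherwise}.
\]
By Lemma \ref{lem:insert} with $t_1=n$, and by \eqref{eq:super}, we have $h_{n+\ell}-h_n\ge Y_n$. Since $\ell v\ge m_\ell$,
\[
\E[Y_n|\mathcal F_n]\ge m_\ell+\kappa\ell\,\mathbf 1_{\{|w^n|\ge\e\}}.
\]
Along each residue class modulo $\ell$, the variables $Y_n-\E[Y_n|\mathcal F_n]$ are martingale differences bounded in $L^2$. So their averages vanish almost surely. Also $\frac1N\sum_{n\le N}(h_{n+\ell}-h_n)\to\ell v$ almost surely. Therefore
\[
\limsup_{N\to\infty}\frac1N\sum_{n\le N}|w^n|\le\e+\frac{\Delta_\ell}{\kappa\ell}\qquad\text{almost surely}.
\]
The left side is nondecreasing in $\delta$. Let $\ell\to\infty$ and then $\e\to0$. \qed

\subsection{Proof of Theorem \ref{th:rough}(ii)}
Fix a large $\ell$, and take $\delta$ from Lemma \ref{lem:avg} with $\e=1$. Suppose that $\E I_{n,t}\le\delta'$ for some $t\le n$, and let $w_z=\mu_n(X_t\in\square_z)$. Insert one slab at time $t$. Lemma \ref{lem:insert} gives $m_{n+\ell}-m_n\ge\E Y(w)$, with $B$ independent of $w$.

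Given $w$, the mean of $Y(w)$ is always at least $\E B$. It is at least $\ell(v+2\kappa)$ on the event $\{I_{n,t}\le\delta\}$, which has probability at least $1-\delta'/\delta$. So for $\delta'$ small enough, depending only on $\ell$,
\[
m_{n+\ell}-m_n-m_\ell\ge\kappa\ell.
\]
The left side is nonnegative for every $n$, and its average over $n\le N$ tends to $\Delta_\ell$. Hence the set of $n$ with $\min_t\E I_{n,t}\le\delta'$ has upper density at most $\Delta_\ell/(\kappa\ell)$. This tends to $0$ as $\ell\to\infty$. \qed

\section{Proofs of the dichotomy}\label{sec:flat}
In Sections \ref{sec:i} and \ref{sec:ii} we prove Theorem \ref{th:flat} assuming only that $\theta_*>0$. The dichotomy then follows by comparison with Section \ref{sec:loc}.

\subsection{Heuristics}
Suppose that $\theta_*>0$. A connector exceeds $\ell v$ by $x$ with probability about $e^{-\theta_*x}$. If $x$ is a large multiple of $\log n$, no such connector is likely to appear in a region of polynomial size. This is where finite dimension is used.

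Now weight the environment by $e^{\theta h_n}$, with $\theta$ just below $\theta_*$. If the polymer has many atoms, we can insert a high connector at any one of them. This costs only $e^{-(\theta_*-\theta)x}$, a small power of $n$, and there are almost $n$ places to do it. So high connectors should be abundant under the weighted law. But this law has a density of polynomial size in some $L^q$ with $q>1$, which is too small to make them abundant.

\subsection{Proof of Theorem \ref{th:flat}(i)}\label{sec:i}
Put $\bar h=h_n-nv$, with $n$ large. By Proposition \ref{prop:fs}(c),
\[
\E e^{\theta_*\bar h}\le n^C,\qquad\E e^{\theta_*\bar h/2}\ge n^{-C}.
\]
The Paley--Zygmund inequality gives $\IP(\bar h\ge-C\log n)\ge n^{-C}$.

By \eqref{eq:control}, $\bar h$ is a convex function of Gaussian noise. Ehrhard's inequality \cite{Eh} implies that $s\mapsto\Phi^{-1}(\IP(\bar h\le s))$ is concave, where $\Phi$ is the standard normal distribution function. Equivalently, $\bar h$ has the law of $\varphi(G)$, with $G$ standard normal and $\varphi$ convex and nondecreasing.

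Let $a=K\sqrt{\log n}$, with $K$ a large constant. The lower bound on the probability above gives $\varphi(a)\ge-C\log n$. The inequality $\IP(G\ge2a)e^{\theta_*\varphi(2a)}\le n^C$ gives $\varphi(2a)\le C\log n$. By convexity, $\varphi$ is $C\sqrt{\log n}$-Lipschitz on $(-\infty,a]$. In particular $|\varphi(0)|$ and $|\varphi(-a)|$ are at most $C\log n$. It follows that
\begin{equation}\label{eq:lower}
\IP(h_n<nv-C\log n)\le1/n,
\end{equation}
and that $-\Delta_n=\E\varphi(G)\ge\varphi(0)\ge-C\log n$.

The event $\{G\le a\}$ contributes at most $C\log n$ to $\E(\varphi(G)-\varphi(0))^2$. Its complement contributes at most $C$, by the Cauchy--Schwarz inequality and $\|\bar h_+\|_4\le C\log n$. This bounds the variance. Finally, by \eqref{eq:mean} and stationarity,
\[
\E\sup_{|x|\le n}h_n(x)\le\theta_*^{-1}\log\big(Cn^d\,\E e^{\theta_*h_n}\big)\le nv+C\log n.
\]
So $M_n\le\Delta_n+C\log n\le C\log n$. \qed

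\subsection{Proof of Theorem \ref{th:flat}(ii)}\label{sec:ii}
Let $A=(2d+2)/\theta_*$, and fix $0<\theta<\theta_*<\theta_1$ with $(\theta_1-\theta)A\le1/4$. Put $s=\max(1,\theta/\lambda)$ and $\e=1/(4s)$. Suppose that
\begin{equation}\label{eq:contra}
\sum_{t=1}^n\E I_{n,t}\ge n^{1-\e}.
\end{equation}
We show that this is impossible for large $n$. Let $B$ be the connector of Lemma \ref{lem:rare} for $x=A\log n$, so that its length $\ell$ and displacement $y$ are $O(\log n)$. Let $k$ be an integer to be chosen later, independently of $n$, and let $n'=n+k\ell$. Only constants with a subscript $k$ depend on $k$.

\medskip\noindent\emph{Step 1: high connectors are rare.}
In an environment of $n'$ kicks, call $j\in\{0,\dots,n'-\ell\}$ \emph{high} if the connector field computed from the kicks $j+1,\dots,j+\ell$ satisfies $B(z)\ge\ell v+x$ for some $|z|\le2n^2$. Let $N$ be the number of high $j$. By Proposition \ref{prop:fs}(d),
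\[
\IP(B\ge\ell v+x)\le e^{-\theta_*x}=n^{-2d-2},
\]
so each $j$ is high with probability at most $Cn^{-2}$. Splitting according to $j$ modulo $\ell$ writes $N$ as a sum of at most $\ell$ binomial variables of mean at most $1$. Hence $\|N\|_q\le C(q)\ell$ for every $q<\infty$. H\"older's inequality and Proposition \ref{prop:fs}(c) at the exponent $\theta_*$ give
\begin{equation}\label{eq:up}
\E\big[e^{\theta h_{n'}}N^k\big]\le C_k\,n^C(\log n)^k\,e^{\theta n'v}.
\end{equation}

\medskip\noindent\emph{Step 2: the polymer has many atoms.}
Let $z_t$ maximize $\mu_n(X_t\in\square_z)$ over $|z|\le n^2$, and let $Z=\#\{1\le t\le n:X_t\in\square_{z_t}\}$. By Proposition \ref{prop:fs}(a),
\[
\E\mu_n(D_n)\le\E h_n[D_n]-m_n\le Cn.
\]
So the cubes with $|z|>n^2$ contribute at most $C$ to \eqref{eq:contra}, and $\E\mu_n(Z)\ge n^{1-\e}/2$. Since $Z\le n$, we deduce with \eqref{eq:lower} that the event
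\[
\mathcal G=\big\{\mu_n(Z)\ge n^{1-\e}/4,\ h_n\ge nv-C\log n\big\}
\]
has probability at least $n^{-\e}/8$.

For $\mathbf t=(t_1<\dots<t_k)$, let $\pi_{\mathbf t}=\mu_n(X_{t_i}\in\square_{z_{t_i}}\text{ for all }i)$. On $\mathcal G$, Jensen's inequality gives $\sum_{\mathbf t}\pi_{\mathbf t}=\mu_n\big(\binom Zk\big)\ge c_kn^{k(1-\e)}$. A second application gives
\begin{equation}\label{eq:atoms}
\sum_{\mathbf t}\pi_{\mathbf t}^{\theta/\lambda}\ge\sum_{\mathbf t}\pi_{\mathbf t}^s\ge c_kn^{k(1-\e s)}=c_kn^{3k/4}.
\end{equation}

\medskip\noindent\emph{Step 3: insertion.}
In an environment of $n'$ kicks, let $\mathcal E_{\mathbf t}$ be the event that $t_i+(i-1)\ell$ is high for every $i\le k$. Then $\sum_{\mathbf t}\mathbf 1_{\mathcal E_{\mathbf t}}\le N^k$.

To estimate one term, realize the environment by inserting slabs at the times $\mathbf t$ into $n$ original kicks. Given the original kicks, the event
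\[
\big\{B_i\big(z_{t_i}+(i-1)y\big)\ge\ell v+x\ \text{ for all }i\le k\big\}
\]
has probability at least $c_ke^{-k\theta_1x}$. For large $n$ it implies $\mathcal E_{\mathbf t}$. By Lemma \ref{lem:insert} it also implies $\tilde h\ge h_n+k(\ell v+x)+\lambda^{-1}\log\pi_{\mathbf t}$. Hence
\[
\E\big[e^{\theta h_{n'}};\mathcal E_{\mathbf t}\big]\ge c_k\,e^{\theta k\ell v}\,e^{-k(\theta_1-\theta)x}\,\E\big[e^{\theta h_n}\pi_{\mathbf t}^{\theta/\lambda};\mathcal G\big].
\]
We sum over $\mathbf t$ and use \eqref{eq:atoms} and $e^{-(\theta_1-\theta)x}\ge n^{-1/4}$. This yields
\[
\E\big[e^{\theta h_{n'}}N^k\big]\ge c_k\,n^{k/2-C}\,e^{\theta n'v}.
\]
If $k$ is fixed large enough, this contradicts \eqref{eq:up} for all large $n$. \qed

\subsection{Proof of Theorem \ref{th:dich}}
Suppose that $0<\theta_*<\lambda$. Then $\Lambda(\lambda)>\lambda v$, so Section \ref{sec:loc} gives $\delta>0$ with $\sum_t\E I_{n,t}\ge\delta n$ for infinitely many $n$. This contradicts Section \ref{sec:ii}. So either $\theta_*\ge\lambda$, which is (F), or $\theta_*=0$, which is (R).

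In particular, (R) is equivalent to $\Lambda(\lambda)>\lambda v$. By \eqref{eq:control}, $h_n$ is a supremum of affine functions of $(\beta,p)$. So $v$ and $\Lambda(\theta)$ are finite convex functions of $(\beta,p)$, hence continuous, and (R) is an open condition. \qed

\subsection{Proof of Theorem \ref{th:rough}(iii)}
Now $\theta_*=0$. Fix any $\theta_1>0$. For large $N$, take the connector of Lemma \ref{lem:rare} with $x=(\log N)/(2\theta_1)$. The ball $\{|z|\le N\}$ contains at least $cN/\log N$ sites at which the variables $B(z)$ are independent. Each of them exceeds $\ell v+x$ with probability at least $cN^{-1/2}$. So if $z^*$ maximizes $B$ over this ball, then $B(z^*)\ge\ell v+x$ except with probability $e^{-c\sqrt N/\log N}$. Since $B(z^*)\ge B(0)$ and $\|B\|_2\le Cx$, we get $\E B(z^*)\ge\ell v+x-1$.

For $N<n\le2N$, apply \eqref{eq:conn} at $z^*$ to $f=T_{\ell+1}\cdots T_n0$, which is stationary and independent of $z^*$. This gives
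\[
M_n\ge\ell v+x-1+m_{n-\ell}-m_n\ge x-1-(m_n-m_{n-\ell}-m_\ell).
\]
The last bracket is nonnegative. Its average over $N<n\le2N$ is $\Delta_\ell+o(\ell)=o(x)$. Thus $M_n\ge x/2$ for all but $o(N)$ of these $n$. As $\theta_1$ is arbitrary, the claim follows. \qed

\section{Proofs of roughness in low dimension and at large noise}\label{sec:low}
\subsection{Structure of the proof}
Case (iii) of Theorem \ref{th:where} is immediate from Proposition \ref{prop:fs}(e), since $\Lambda(\lambda)/\lambda\ge c_0\lambda\beta^2-C_0>v$ for large $\beta$.

For the other cases set $\theta=\lambda/2$. It is enough to show that $\Lambda(2\theta)>2\Lambda(\theta)$, because $2\Lambda(\theta)\ge\lambda v$. Define a deterministic law on paths, and an exponential moment for two independent copies of it, by
\[
\Q_n(\cdot)=\frac{\E[e^{\theta h_n}\mu_n(\cdot)]}{\E e^{\theta h_n}},\qquad
\mathcal Z_n=\Q_n^{\otimes2}\Big(\exp\Big\{\theta^2\beta^2\sum_{k=1}^nV(X_k-X'_k)\Big\}\Big).
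\]
\begin{proposition}\label{prop:second}
$\E e^{2\theta h_n}\ge(\E e^{\theta h_n})^2\,\mathcal Z_n$.
\end{proposition}

The law $\Q_n$ is not explicit and need not be Markovian. To bound $\mathcal Z_n$ we need only the mean size of its increments,
\[
\sigma(r)=\inf_{u\in\R^d}\ \limsup_{n\to\infty}\ \frac1n\sum_{t=0}^{n-r}\Q_n\big(|X_{t+r}-X_t-ru|\big).
\]
\begin{lemma}\label{lem:pin}
If $\sum_{r\ge1}(1+\sigma(r))^{-d}=\infty$, then $\liminf_n\frac1n\log\mathcal Z_n>0$.
\end{lemma}
We now write $\Lambda(\theta,p)$ to show the slope.
\begin{lemma}\label{lem:disp}
We always have $\sigma(r)\le Cr$. Suppose that for some $u\in\R^d$ and $K<\infty$,
\begin{equation}\label{eq:curv}
\Lambda(\theta,p+q)\le\Lambda(\theta,p)+\theta\,u\cdot q+K|q|^2\qquad\text{for }|q|\le1.
\end{equation}
Then $\sigma(r)\le C\sqrt{r\log r}$ for $r\ge2$, with $C$ depending also on $K$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:where}(i) and (ii)]
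By Proposition \ref{prop:second} and Lemma \ref{lem:pin}, (R) holds whenever $\sum_r(1+\sigma(r))^{-d}$ diverges. If $d=1$ it diverges because $\sigma(r)\le Cr$.

Let $d=2$. The function $\Lambda(\theta,\cdot)$ is finite and convex, so \eqref{eq:curv} holds for almost every $p$ by Alexandrov's theorem. For these $p$ the series diverges, like $\sum_r(r\log r)^{-1}$. The remaining slopes in (F) form a null set, which is closed by Theorem \ref{th:dich}.

If $H$ is a quadratic form, then $H(p+q)=H(p)+\nabla H(p)\cdot q+H(q)$. The change of variables $X_t\mapsto X_t-t\nabla H(p)$ translates each kick, which preserves the law of the environment. So $h_n$ at slope $p$ has the law of $nH(p)$ plus $h_n$ at slope $0$. The phase is then the same at all slopes.
\end{proof}

\subsection{Elements of proof}
\begin{proof}[Proof of Proposition \ref{prop:second}]
Let $W$ be the normalized partition function of an ordinary polymer with reference law $\Q_n$:
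\[
W=\int\Q_n(\mathrm dY)\exp\Big\{\theta\beta\sum_{k=1}^n\xi_k(Y_k)-\frac n2\theta^2\beta^2V(0)\Big\}.
\]
A Gaussian computation gives $\E W^2=\mathcal Z_n$. For fixed $Y$, the exponential is the Cameron--Martin density of the shift $\xi_k\mapsto\xi_k+\theta\beta V(\cdot-Y_k)$. This shift turns $h_n$ into $h_n[\Psi_Y]$, where $\Psi_Y=\theta\beta^2\sum_kV(X_k-Y_k)$. By \eqref{eq:gibbs},
\[
\E\big[e^{\theta h_n}W\big]=\int\Q_n(\mathrm dY)\,\E e^{\theta h_n[\Psi_Y]}\ge\int\Q_n(\mathrm dY)\,\E\big[e^{\theta h_n}\mu_n(e^{\theta\Psi_Y})\big]=\mathcal Z_n\,\E e^{\theta h_n}.
\]
By the Cauchy--Schwarz inequality, the left side is at most $(\mathcal Z_n\,\E e^{2\theta h_n})^{1/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:disp}]
By \eqref{eq:gibbs} and Proposition \ref{prop:fs}(a), $\Q_n(e^{\theta D_n})\le e^{Cn}$. Hence
\begin{equation}\label{eq:Dn}
\Q_n(D_n)\le Cn,
\end{equation}
which gives $\sigma(r)\le Cr$.

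Now assume \eqref{eq:curv}. Fix $r\ge2$ and an offset $j\in\{0,\dots,r-1\}$. Let $U_i=X_{j+(i+1)r}-X_{j+ir}$ be the increments over the $n/r+O(1)$ complete blocks in $[0,n]$. Let $q$ be a coordinate vector multiplied by $\sqrt{(\log r)/r}$. For signs $s_i=\pm1$, put $\Psi=\sum_is_i\,q\cdot U_i$.

Adding $\Psi$ to the control problem amounts to using the slope $p+s_iq$ on the $i$th block. Apply Proposition \ref{prop:fs}(b) block by block, and then (c). With $C_r$ accounting for the two incomplete blocks, we obtain
\[
\E e^{\theta h_n[\Psi]}\le C_r\prod_ir^Ce^{r\Lambda(\theta,p+s_iq)}.
\]
By \eqref{eq:gibbs}, \eqref{eq:curv} and $r|q|^2=\log r$, it follows that
\[
\Q_n\Big(\exp\Big\{\theta\sum_is_i\,q\cdot(U_i-ru)\Big\}\Big)\le\exp\Big\{\frac{Cn\log r}r+o(n)\Big\},
\]
uniformly in the signs. Summing over the $2^{n/r+O(1)}$ choices of signs gives a bound of the same form with $|q\cdot(U_i-ru)|$ in the exponent. By Jensen's inequality,
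\[
\sum_i\Q_n\big(|q\cdot(U_i-ru)|\big)\le\frac{Cn\log r}r+o(n).
\]
Divide by $n|q|$, and sum over the $r$ offsets and the $d$ coordinates.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pin}]
Choose $a>0$ so small that $V\ge V(0)/2$ on $[-a,a]^d$. Put $\bar X_k=[X_k/a]$ and $b=e^{\theta^2\beta^2V(0)/2}-1>0$. Since $V\ge0$,
\[
\mathcal Z_n\ge\Q_n^{\otimes2}\Big(\prod_{k=1}^n\big(1+b\mathbf 1_{\{\bar X_k=\bar X'_k\}}\big)\Big)=\sum_{\tau\subset\{1,\dots,n\}}b^{|\tau|}\,\Q_n^{\otimes2}\big(\bar X_k=\bar X'_k\text{ for all }k\in\tau\big).
\]
Two independent copies of a discrete variable agree with probability at least $e^{-\Ent}$, by Jensen's inequality. Let $\mathsf e_n(t,r)$ be the entropy of $\bar X_{t+r}-\bar X_t$ under $\Q_n$. Write $\tau=\{t_1<t_2<\cdots\}$ and $t_0=0$. By subadditivity of entropy,
\begin{equation}\label{eq:renewal}
\mathcal Z_n\ge\sum_\tau\prod_{i=1}^{|\tau|}b\,e^{-\mathsf e_n(t_{i-1},\,t_i-t_{i-1})}.
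\end{equation}

A $\Z^d$-valued variable at mean distance $m$ from some fixed point has entropy at most $C+d\log(1+m)$. So $\mathsf e_n(t,r)\le C\log n$ by \eqref{eq:Dn}. By concavity of the logarithm, also
\[
\mathsf e(r):=\limsup_{n\to\infty}\frac1n\sum_{t=0}^{n-r}\mathsf e_n(t,r)\le C+d\log(1+\sigma(r)).
\]
By assumption we can therefore choose $R$ with $\Sigma:=b\sum_{r\le R}e^{-\mathsf e(r)}>1$. Define a probability on $\{1,\dots,R\}$ by $\gamma(r)=be^{-\mathsf e(r)}/\Sigma$, and let $\bar r$ be its mean.

Let $\tau$ be the set of points in $\{1,\dots,n\}$ of a renewal process started at $0$ with increments of law $\gamma$. The Gibbs variational principle bounds the logarithm of \eqref{eq:renewal} from below by $\Ent(\tau)$ plus the mean logarithm of the summand. We have $\Ent(\tau)=n\,\Ent(\gamma)/\bar r+o(n)$. By the renewal theorem, the probability that $t$ and $t+r$ are consecutive points tends to $\gamma(r)/\bar r$ as $t\to\infty$. Any fixed number of initial times contributes only $O(\log n)$. Hence
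\[
\liminf_{n\to\infty}\frac1n\log\mathcal Z_n\ge\frac1{\bar r}\sum_{r\le R}\gamma(r)\big(\log b-\mathsf e(r)-\log\gamma(r)\big)=\frac{\log\Sigma}{\bar r}>0.\qedhere
\]
\end{proof}

\appendix
\section{Finite-size estimates}\label{app}
We prove Proposition \ref{prop:fs}. Of the results above, the proof uses only \eqref{eq:mean} and Lemma \ref{lem:gibbs}.

\subsection{A priori bounds}
Let $\varrho$ be the standard Gaussian law conditioned on the unit ball, and let $\bar\xi_k=\xi_k\star\varrho$. Suppose that $|x-x'|\le\sqrt d$. Take a Brownian motion conditioned to be in the unit ball at time $1$, and add $x+t(x'-x)$ to it. This gives a law admissible from $x$, of bounded cost, whose endpoint has law $\varrho$ translated by $x'$. With \eqref{eq:mean} we get
\begin{equation}\label{eq:junction}
T_kf(x)\ge f(x')+\beta\bar\xi_k(x')-C_0\qquad\text{for }f\in\mathcal S,\ |x-x'|\le\sqrt d.
\end{equation}
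Iterating with $x=x'=0$ gives $h_n\ge\sum_{k\le n}(\beta\bar\xi_k(0)-C_0)$. The $\bar\xi_k(0)$ are i.i.d.\ centred nondegenerate Gaussians. This proves $m_n\ge-C_0n$ and the first bound in (e).

For an admissible $\nu$ we have $\nu(D_n)\le n\sqrt d+\nu(\int_0^n|\alpha_t|\dd t)$. Since $L$ is superlinear, $2\nu(D_n)-\nu(\int_0^nL(\alpha_t)\dd t)\le C_0n$. So, with $z_0=0$ and a larger $C_0$,
\[
h_n\le h_n[D_n]\le C_0n+\sup_{z_1,\dots,z_n\in\Z^d}\ \sum_{k=1}^n\Big(\beta\sup_{\square_{z_k}}\xi_k-|z_k-z_{k-1}|\Big).
\]
Bounding the exponential of the supremum by a sum gives
\[
\E e^{\theta h_n[D_n]}\le\Big(e^{C_0\theta}\ \E e^{\theta\beta\sup_{\square_0}\xi_1}\sum_{z\in\Z^d}e^{-\theta|z|}\Big)^n.
\]
This completes (a). The choice $\theta=1/\beta$ and Jensen's inequality give the second bound in (e).

\subsection{Submultiplicativity}
Let $f$ be as in (b), and let $f^*=\sup_x\{f(x)-|x|/r\}$. By \eqref{eq:mean},
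\[
e^{\theta f^*}\le C\int e^{\theta f(x)-\theta|x|/r}\dd x,\qquad\text{so}\qquad\E e^{\theta f^*}\le Cr^d\,\E e^{\theta f(0)}.
\]
Since $\Psi\mapsto h_r[\Psi]$ is monotone and convex,
\[
T_1\cdots T_rf(0)\le f^*+h_r[D_r/r]\le f^*+\Big(1-\frac1r\Big)h_r+\frac1rh_r[D_r].
\]
Here $f^*$ is independent of the other terms. By H\"older's inequality, the exponential moment of those terms is at most $(\E e^{\theta h_r})^{1-1/r}(\E e^{\theta h_r[D_r]})^{1/r}$. By (a) this is at most $C\E e^{\theta h_r}$, which proves (b).

Let $a_n=\log\E e^{\theta h_n}$. By (b), $a_{r+n}\le a_r+a_n+C\log(2r)$. Hence $\limsup_na_n/n\le(a_r+C\log(2r))/r$ for every $r$. So $\Lambda(\theta)$ exists, it is finite by (a), and
\begin{equation}\label{eq:half}
a_r\ge r\Lambda(\theta)-C\log(2r).
\end{equation}

\subsection{Construction of connectors}
For any connector $B$ of length $\ell$, concatenation shows that $h_{j\ell}$ is at least a sum of $j$ independent copies of $B$. Letting $j\to\infty$ gives $\E e^{\theta B}\le e^{\ell\Lambda(\theta)}$.

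Now let $\ell\ge3$ and $n=\ell-2$. On the event $\{\mu_n(D_n>Kn)\ge1/2\}$, Lemma \ref{lem:gibbs} gives $h_n\le h_n[D_n]-Kn+\lambda^{-1}\log2$. By (a), we can fix $K$ so large that this event contributes at most half of $\E e^{\theta h_n}$.

Off this event, one of the at most $Cn^d$ nonempty path events $G_y=\{D_n\le Kn,\ X_n\in\square_y\}$ has $\mu_n(G_y)\ge cn^{-d}$. Let $h^y=\sup\{J_n(\nu):\nu(G_y)=1\}$. By Lemma \ref{lem:gibbs}, $h^y\ge h_n+\lambda^{-1}\log\mu_n(G_y)$. Hence there is a deterministic $y$ with
\begin{equation}\label{eq:hy}
\E e^{\theta h^y}\ge\ell^{-C}\,\E e^{\theta h_n}.
\end{equation}
The variable $h^y$ depends only on the kicks in the ball of radius $Kn$. It is at most $h_n$, and at least the Gaussian variable $J_n(\mathsf W(\cdot|G_y))$. So all its moments are finite.

Compute $h^y$ from the kicks $\xi_2,\dots,\xi_{\ell-1}$, and set
\[
B=\beta\bar\xi_1(0)+h^y+\beta\inf_{\square_y}\bar\xi_\ell-2C_0.
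\]
Let $x\in\square_0$. Use \eqref{eq:junction} to go from $x$ to $0$ in the first step. Then use a law supported on $G_y$ for the next $\ell-2$ steps. Finally use \eqref{eq:junction} to go from $\square_y$ to $x+y$. This proves \eqref{eq:conn} on $\square_0$, and translation gives it everywhere. So $B$ is a connector.

The three random terms of $B$ are independent. By \eqref{eq:hy} and the bound already proved for connectors,
\[
\ell^{-C}\,\E e^{\theta h_{\ell-2}}\le\E e^{\theta B}\le e^{\ell\Lambda(\theta)}.
\]
Together with \eqref{eq:half}, this gives (c) and (d). \qed

\begin{thebibliography}{99}\small
\bibitem{BD} Y. Bakhtin and D. Dow. Differentiability of the effective Lagrangian for Hamilton--Jacobi--Bellman equations in dynamic random environments. arXiv:2305.17276.
\bibitem{BK} Y. Bakhtin and K. Khanin. On global solutions of the random Hamilton--Jacobi equations and the KPZ problem. \emph{Nonlinearity} 31 (2018). arXiv:1708.02134.
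\bibitem{BC} E. Bates and S. Chatterjee. The endpoint distribution of directed polymers. \emph{Ann. Probab.} 48 (2020).
\bibitem{CGT} G. Cannizzaro, M. Gubinelli and F. Toninelli. Gaussian fluctuations for the stochastic Burgers equation in dimension $d\ge2$. \emph{Comm. Math. Phys.} 405 (2024).
\bibitem{CH} P. Carmona and Y. Hu. On the partition function of a directed polymer in a Gaussian random environment. \emph{Probab. Theory Related Fields} 124 (2002).
\bibitem{Ch} S. Chatterjee. Superconcentration in surface growth. arXiv:2103.09199.
\bibitem{CSY} F. Comets, T. Shiga and N. Yoshida. Directed polymers in a random environment: path localization and strong disorder. \emph{Bernoulli} 9 (2003).
\bibitem{CV} F. Comets and V. Vargas. Majorizing multiplicative cascades for directed polymers in random media. \emph{ALEA} 2 (2006).
\bibitem{CNN} C. Cosco, S. Nakajima and M. Nakashima. Law of large numbers and fluctuations in the sub-critical and $L^2$ regions for SHE and KPZ equation in dimension $d\ge3$. \emph{Stochastic Process. Appl.} 151 (2022).
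\bibitem{DS} B. Derrida and H. Spohn. Polymers on disordered trees, spin glasses, and traveling waves. \emph{J. Stat. Phys.} 51 (1988).
\bibitem{DGRZ} A. Dunlap, Y. Gu, L. Ryzhik and O. Zeitouni. Fluctuations of the solutions to the KPZ equation in dimensions three and higher. \emph{Probab. Theory Related Fields} 176 (2020).
\bibitem{Eh} A. Ehrhard. Sym\'etrisation dans l'espace de Gauss. \emph{Math. Scand.} 53 (1983).
\bibitem{FS} W. H. Fleming and H. M. Soner. \emph{Controlled Markov Processes and Viscosity Solutions}, 2nd ed. Springer, 2006.
\bibitem{Fo} H. F\"ollmer. An entropy approach to the time reversal of diffusion processes. In \emph{Stochastic Differential Systems}, Lecture Notes in Control and Inform. Sci. 69. Springer, 1985.
\bibitem{JL} S. Junk and H. Lacoin. Strong disorder and very strong disorder are equivalent for directed polymers. arXiv:2402.02562.
\bibitem{Ke} H. Kesten. On the number of self-avoiding walks. \emph{J. Math. Phys.} 4 (1963).
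\bibitem{La} H. Lacoin. New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$. \emph{Comm. Math. Phys.} 294 (2010).
\bibitem{LZ} D. Lygkonis and N. Zygouras. Edwards--Wilkinson fluctuations for the directed polymer in the full $L^2$-regime for dimensions $d\ge3$. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 58 (2022).
\bibitem{MU} J. Magnen and J. Unterberger. The scaling limit of the KPZ equation in space dimension 3 and higher. \emph{J. Stat. Phys.} 171 (2018).
\bibitem{MN} I. Matic and J. Nolen. A sublinear variance bound for solutions of a random Hamilton--Jacobi equation. arXiv:1206.2937.
\bibitem{NP} C. M. Newman and M. S. T. Piza. Divergence of shape fluctuations in two dimensions. \emph{Ann. Probab.} 23 (1995).
\bibitem{PV} G. Paouris and P. Valettas. A Gaussian small deviation inequality for convex functions. \emph{Ann. Probab.} 46 (2018).
\bibitem{Va} V. Vargas. Strong localization and macroscopic atoms for directed polymers. \emph{Probab. Theory Related Fields} 138 (2007).
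\bibitem{Wo} D. E. Wolf. Kinetic roughening of vicinal surfaces. \emph{Phys. Rev. Lett.} 67 (1991).
\end{thebibliography}

\end{document}
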